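\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\R^{3\times3}_{sym}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv}

\title[Stress-Free Microstructures without Laminates]{On Stress-Free Microstructures without Laminates in Three-Dimensional Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that twins and $T_N$-structures do not account for all flexibility in the $m$-well problem of three-dimensional elasticity. We construct a finite set of strains which supports no nontrivial laminate, of finite or infinite order, and which nevertheless admits \emph{exactly stress-free} microstructures for an open set of affine boundary data. Both properties survive small perturbations of the wells and the passage to $SO(3)$-invariant wells. Thus the amended form of Tartar's conjecture, which is a theorem in the plane, fails in three dimensions for strains, for frame-indifferent wells and for finite sets of gradients. The associated singularly perturbed energy decays algebraically, in contrast to that of the $T_3$-structure of Bhattacharya, Firoozye, James and Kohn.
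\end{abstract}

\maketitle

\section{Introduction}

This article concerns the $m$-well problem for the symmetrized gradient,
\begin{align}\label{eq:incl}
e(u):=\tfrac12(\nabla u+(\nabla u)^t)\in K:=\{e^{(1)},\dots,e^{(m)}\}\subset\Sy\quad\text{a.e. in }\Omega,
\end{align}
where $\Omega\subset\R^3$ is a bounded Lipschitz domain. Its solutions model stress-free states of a solid with $m$ phases. The basic question, going back to \cite{BFJK94}, is which sets $K$ can form microstructure. Indergand, Kochmann, R\"uland, Tribuzio and Zillinger \cite{IKRTZ} analysed a $T_3$-structure, the simplest set of incompatible strains which does so, and asked for a systematic treatment of the problem. The natural goal of such a treatment would be to trace every loss of rigidity back to lamination. We prove that this is impossible.

\subsection{Laminates, $T_N$-structures and Tartar's conjecture}
Write $a\odot n:=\frac12(a\otimes n+n\otimes a)$ and $\Lambda:=\{a\odot n: a,n\in\R^3\}$. Two strains are \emph{compatible} if their difference lies in $\Lambda$. A function is \emph{$\Lambda$-convex} if it is convex on all segments with direction in $\Lambda$. We use the same term for other cones.

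\begin{defi}
A compactly supported probability measure $\nu$ on $\Sy$ with barycentre $\bar\nu$ is a \emph{laminate} if $g(\bar\nu)\le\int g\,d\nu$ for all $\Lambda$-convex $g:\Sy\to\R$. Laminates on $\R^{3\times3}$ are defined in the same way with rank-one convex functions. A compact set is \emph{laminate-free} if every laminate supported in it is a Dirac mass.
\end{defi}

Laminates include all measures obtained by repeated layering, and their limits. A laminate-free set therefore contains no compatible pair and no $T_N$-structure for any $N$, and it equals its (symmetrized) rank-one convex hull \cite{P93,M99}.

Tartar conjectured that the absence of rank-one connections excludes microstructure. The Tartar square \cite{T93} and the $T_3$-structure of \cite{BFJK94} refute this, but both do so through laminates of infinite order. This leads to the amended conjecture that \emph{laminate-free sets support no microstructure}. In the plane it is true. For strains this is shown in \cite{BFJK94}, and for compact subsets of $\R^{2\times2}$ it is the theorem of Faraco and Sz\'ekelyhidi \cite{FS08}.

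\subsection{Main results in the qualitative setting}
In three dimensions the amended conjecture fails, even for exact solutions and on an open set of configurations.

\begin{thm}[Flexibility without laminates]\label{thm:lin}
There are $m\in\mathbb N$ and nonempty open sets $\mathcal O\subset(\Sy)^m$ and $\mathcal B\subset\Sy$ such that for every $(e^{(1)},\dots,e^{(m)})\in\mathcal O$ the set $K=\{e^{(1)},\dots,e^{(m)}\}$ is disjoint from $\mathcal B$ and has the following properties.
\begin{itemize}
\item[(i)] $K$ is laminate-free.
\item[(ii)] For every $\bar e\in\mathcal B$ and every bounded Lipschitz domain $\Omega$, the inclusion \eqref{eq:incl} has a solution with $u-\bar ex\in W^{1,p}_0(\Omega,\R^3)$ for all $p<\infty$ and $e(u)\in W^{s,1}(\Omega)$ for some $s>0$.
\end{itemize}
\end{thm}

The phenomenon is not an effect of geometric linearization.

\begin{thm}[Frame-indifferent wells and finite sets of gradients]\label{thm:nonlin}
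Let $K$ be as in Theorem \ref{thm:lin}, let $\delta>0$ be sufficiently small, and set $K_\delta:=\bigcup_{j=1}^m SO(3)(I+\delta e^{(j)})$.
\begin{itemize}
\item[(i)] $K_\delta$ is laminate-free.
\item[(ii)] There is a \emph{finite} set $K_\delta'\subset K_\delta$ such that for every $\bar e\in\mathcal B$ and every bounded Lipschitz domain $\Omega$ there is a Lipschitz map $y$ with $\nabla y\in K'_\delta$ a.e. in $\Omega$ and $y(x)=(I+\delta\bar e)x$ on $\p\Omega$.
\end{itemize}
\end{thm}

The rank-one convex hulls of $K$, $K_\delta$ and $K'_\delta$ thus predict that no nontrivial average strain can be recovered, while in fact an open set of strains is recovered without stress. By the planar results above, three is the smallest dimension in which this can happen. Padding with zeros gives laminate-free finite sets with non-affine exact solutions in all higher dimensions. Our number $m$ comes from a covering argument, and we do not determine its least possible value.

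\subsection{Main result in the quantitative setting}
As in \cite{IKRTZ}, we measure the complexity of a microstructure by adding surface energy:
\begin{align*}
E_\epsilon(\bar e):=\inf\Big\{\int_\Omega|e(u)-\chi|^2dx+\epsilon|D\chi|(\Omega):\ u-\bar ex\in H^1_0(\Omega,\R^3),\ \chi\in BV(\Omega,K)\Big\}.
\end{align*}

\begin{thm}[Algebraic scaling]\label{thm:scaling}
Let $K$, $\bar e$ and $\Omega$ be as in Theorem \ref{thm:lin}. There are $c,C,s>0$ such that
\[
c\,\epsilon\le E_\epsilon(\bar e)\le C\epsilon^{s}\quad\text{for all }\epsilon\in(0,1).
\]
\end{thm}

For the $T_3$-structure in \cite{IKRTZ} and for the Tartar square \cite{RT22}, the energy is at least of order $\exp(-c_\alpha|\log\epsilon|^{1/2+\alpha})$ for every $\alpha>0$. Our microstructures are therefore asymptotically much cheaper than these infinite order laminates.

\subsection{Main challenges and ideas}
The difficulty is that strains form laminates very easily. The cone $\Lambda$ is the hypersurface on which the middle eigenvalue $\lambda_2$ vanishes, so every incompatible pair $A,A'$ is oriented by the sign of $\lambda_2(A-A')$. If three strains are oriented cyclically, the intermediate value theorem makes each of them compatible with a point of the opposite side, and they form a $T_3$-structure (cf. \cite{CS13}). A laminate-free set must hence be totally ordered. In particular, it cannot be the orbit of a strain under a point group, unless it is a single point.

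We use three ideas. First, we stretch one shear component by a large factor $L$. As $L\to\infty$ the cone $\Lambda$ degenerates, and near two parallel hyperplanes one can then place arbitrarily fine nets of wells which are laminate-free.

Second, we add two wells $W^\pm$, and construct a barrier function which prevents laminates from mixing $W^+$ with the other wells. A resonant oscillation crosses this barrier. It splits a strain $B$, which is almost compatible with both $W^+$ and $W^-$, into strains close to the nets.

Third, we close a loop. Four further splittings turn each of the latter strains into a mixture of wells and strains close to $B$. Iterating the loop gives an exact solution. Laminates can imitate every step except the resonant one.

\subsection{Relation to the literature}
The resonance of three waves is \v Sver\'ak's mechanism \cite{S92} for separating rank-one convexity from quasiconvexity. Milton used it to construct composites which laminates cannot mimic \cite{Mi02}; see also \cite{G18}. A complex version, also due to \v Sver\'ak, gives a laminate-free torus in $\R^{6\times2}$ with nontrivial quasiconvex hull, see \cite{M99}. This is the closest predecessor of our results, but that set is infinite, is not frame-indifferent and requires six components.

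Conti, Dolzmann and Dondl \cite{CDD26} and Gammer \cite{Ga26} recently found $\Lambda$-convex functions on $\Sy$ which are not quasiconvex, and \cite{CDD26} also treats $SO(3)$-invariant functions. The three waves in Section \ref{sec:barrier} are, up to a change of coordinates, those of \cite{CDD26}. These results show that laminates can fail to be optimal for an energy. They do not decide whether wells without any laminate can form a microstructure.

Exact solutions for finite sets without compatible pairs are due to Kirchheim and Preiss \cite{K03}; see also \cite{FS18,ST23}. Like the general theory in \cite{MS03,KMS03}, these constructions rely on a large rank-one convex hull, which is absent here. We borrow the pyramid construction for scalar inclusions \cite{C93,DM99}, and the gluing of rank-one convex functions which underlies the locality of their hulls \cite{K03}. Fractional regularity of convex integration solutions and its relation to scaling were studied in \cite{RZZ20,RTZ19}.

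\subsection{Outline of the article}
Part \ref{part:1} proves Theorems \ref{thm:lin} and \ref{thm:nonlin}. After the preliminaries in Section \ref{sec:pre}, we construct the barrier in Section \ref{sec:barrier} and the wells in Section \ref{sec:wells}. Section \ref{sec:nolam} excludes laminates, and Section \ref{sec:exact} produces the solutions. Part \ref{part:2} contains the proof of Theorem \ref{thm:scaling}.

\part{Qualitative Results}\label{part:1}

\section{Preliminaries and main definitions}\label{sec:pre}

\subsection{Strain compatibility in stretched coordinates}
Call $X\in\Sy$ a \emph{twin} if its eigenvalues satisfy $\lambda_1<0=\lambda_2<\lambda_3$. A singular symmetric matrix with a negative principal $2\times2$ minor is a twin. In terms of unit eigenvectors $v_i$, a twin factors as
\begin{align}\label{eq:twin}
X=\big(\sqrt{\lambda_3}\,v_3+\sqrt{-\lambda_1}\,v_1\big)\odot\big(\sqrt{\lambda_3}\,v_3-\sqrt{-\lambda_1}\,v_1\big).
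\end{align}
Since the eigenvalues are simple, the factors can locally be chosen continuous in $X$.

For $L\ge1$ and $z=(\tau,\sigma,\zeta,\rho,\eta,\mu)\in\R^6$ we set
\[
M_L(z):=\begin{pmatrix}\tau&\sigma&\rho\\ \sigma&\zeta&L\mu\\ \rho&L\mu&\eta\end{pmatrix},\qquad q_1(z):=\sigma^2-\tau\zeta,\qquad q_2(z):=\rho^2-\tau\eta .
\]
We regard $\tau,\dots,\mu$ also as coordinate functions. Let $\Lambda_L:=M_L^{-1}(\Lambda)$, and for $G\in\R^{3\times3}$ let $z(G):=M_L^{-1}(\sym G)$, so that $|z(G)|\le|G|$. Expanding the determinant gives
\begin{align}
\det M_L(z)&=-L^2\tau\mu^2+2L\sigma\rho\mu+\tau\zeta\eta-\sigma^2\eta-\zeta\rho^2,\label{eq:det1}\\
\tau\det M_L(z)&=q_1q_2-(L\tau\mu-\sigma\rho)^2.\label{eq:det2}
\end{align}
The limiting cone is
\[
\Lambda_\infty:=\{z:\ q_1\ge0,\ q_2\ge0,\ \tau\mu=0\}.
\]

\begin{lem}\label{lem:limit}
Let $D\subset\R^6$ be compact and convex. Let $g$ be $C^2$ near $D$, with $D^2g(z)[X,X]\ge0$ for $z\in D$ and $X\in\Lambda_\infty$. For every $\gamma>0$, the function $g+\gamma|\cdot|^2$ is $\Lambda_L$-convex on $D$ for all large $L$.
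\end{lem}
\begin{proof}
Matrices in $\Lambda$ are singular and have nonpositive principal $2\times2$ minors. On $\Lambda_L$ we thus have $q_1,q_2\ge0$ and, by \eqref{eq:det2}, $L|\tau\mu|\le|\sigma\rho|+\sqrt{q_1q_2}$. So every limit of unit vectors in $\Lambda_L$, as $L\to\infty$, belongs to $\Lambda_\infty$. The claim follows by compactness.
\end{proof}

\subsection{Piecewise affine patterns}

\begin{defi}
A \emph{tiling} of a bounded open set $\omega\subset\R^3$ is a countable family of disjoint open axis-parallel cubes in $\omega$ which covers $\omega$ up to a null set and whose side lengths satisfy $\sum_i\ell_i^{3-s}<\infty$ for some $s\in(0,1)$. A \emph{pattern} on $\omega$ is a Lipschitz map $\varphi:\R^3\to\R^3$ which vanishes outside $\omega$, is affine on each cube of a tiling of $\omega$, and has only finitely many different gradients on these cubes. For $G\in\R^{3\times3}$ and $\mathcal Z\subset\R^{3\times3}$ we write $G\to\mathcal Z$ if there is a pattern $\varphi$ on $(0,1)^3$ with $G+\nabla\varphi\in\mathcal Z$ a.e. in $(0,1)^3$.
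\end{defi}

A Lipschitz domain contains at most $C4^k$ maximal dyadic cubes of side $2^{-k}$, so these form a tiling. The same bound holds, with an absolute constant, for convex subsets of the unit cube and for their complements. Inserting rescaled patterns into the cubes of a pattern shows that $\to$ is transitive: if $G\to\mathcal Z$, and $G'\to\mathcal Z'$ for all $G'\in\mathcal Z$, then $G\to\mathcal Z'$.

\begin{lem}[Exhaustion]\label{lem:exh}
Consider finitely many tilings of the unit cube. In each of them let some cubes, of total volume less than one, be marked. Start from a tiling of $\omega$ with all cubes marked, and repeatedly replace every marked cube by a rescaled copy of one of the given tilings. Then the marked volume decays geometrically, and the unmarked cubes of all generations form a tiling of $\omega$.
\end{lem}
\begin{proof}
By dominated convergence there are $s>0$ and $\theta<1$ such that, in each given tiling, $\sum\ell_i^{3-s}$ is at most $\theta$ over the marked cubes and at most $C$ over all cubes. Generation $k$ then contributes at most $C\theta^{k}$ to this sum.
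\end{proof}

In particular, a pattern on a convex polytope gives a pattern on the unit cube with the same gradients: place a copy of the polytope in the cube, tile the rest by marked cubes, and repeat.

Let $a\in\R^3$, and let $\mathcal P\subset\R^3$ be finite with $0$ in the interior of $\conv\mathcal P$. The \emph{pyramid} $\varphi(x)=a\,(\min_{p\in\mathcal P}(1+p\cdot x))_+$ is a pattern on a convex polytope. Hence
\begin{align}\label{eq:pyr}
G\to\{G+a\otimes p:\ p\in\mathcal P\}.
\end{align}
We mostly use the following case. Let $n\neq0$, let $n_1,n_2,n_3$ be linearly independent with sum $3n$, and let $t_0>0>t_1,t_2,t_3$. Then
\begin{align}\label{eq:split}
G\to\{G+t_0\,a\otimes n\}\cup\{G+t_i\,a\otimes n_i:\ i=1,2,3\}.
\end{align}
The polytope is now a simplex, and each of the four values is taken on a set of positive measure. We call \eqref{eq:split} a \emph{splitting of $G$ along $a\otimes n$}, and the four values its \emph{children}. The vectors $n_i$ can be taken as close to $n$ as we wish.

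\begin{lem}[Rounding]\label{lem:round}
For all $G$ and $h>0$ we have $G\to\{G'\in h\mathbb Z^{3\times3}:|G'-G|\le5h\}$. The exponent $s$ and the bound on $\sum\ell_i^{3-s}$ can be chosen independently of $G$ and $h$.
\end{lem}
\begin{proof}
Treat the rows in turn. If $p$ is the $j$-th row and $p^*$ a nearest point of $h\mathbb Z^3$, apply \eqref{eq:pyr} with $a=e_j$ and $\mathcal P=p^*-p+\{\pm h\}^3$. The polytope lies between two balls with a fixed ratio of radii, and the pyramid is affine on eight convex pieces. The count of dyadic cubes above therefore gives absolute constants in Lemma \ref{lem:exh}.
\end{proof}

The next lemma turns a periodic layer into a pattern, with a uniformly small error in the gradient. We regard maps of $(x_1,x_2)$ as maps on $\R^3$ which do not depend on $x_3$.

\begin{lem}[Tapering]\label{lem:taper}
Let $\psi\in C^\infty(\R\times[-T,T],\R^3)$ be periodic in $x_1$ and vanish for $x_2=\pm T$. Then $0\to\mathcal Z$ for every open neighbourhood $\mathcal Z$ of the range of $\nabla\psi$.
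\end{lem}
\begin{proof}
For small $\gamma>0$ let $d(x_1,x_3):=1-\gamma|x_1|-\gamma^2|x_3|$. On the octahedron $\omega:=\{|x_2|<Td\}$ set
\[
\vartheta(x_1,x_3):=\int_0^{x_1}\frac{dt}{d(t,x_3)},\qquad \varphi(x):=d\,\psi\Big(\vartheta,\frac{x_2}{d}\Big).
\]
Then $d\,\p_1\vartheta=1$ and $d\,\p_3\vartheta=\pm\gamma(1-d/d(0,x_3))$. Consequently
\[
\nabla\varphi=\p_1\psi\otimes d\nabla\vartheta+\p_2\psi\otimes e_2+\Big(\psi-\frac{x_2}{d}\p_2\psi\Big)\otimes\nabla d=(\nabla\psi)\Big(\vartheta,\frac{x_2}d\Big)+O(\gamma).
\]
So $\varphi$ is Lipschitz, and it vanishes on $\p\omega$. The planes $x_1=0$ and $x_3=0$ cut $\omega$ into four tetrahedra $\omega'$. On each of them $\varphi$ is smooth, with $|\nabla^2\varphi|\le C/d\le C/\dist(\cdot,\p\omega')$.

Subdividing a Whitney decomposition, choose a locally finite triangulation of $\omega'$ by uniformly nondegenerate simplices $\Delta$ of diameter comparable to $\gamma\dist(\Delta,\p\omega')$. Then $\sum_\Delta(\operatorname{diam}\Delta)^{3-s}<\infty$ for $s<1$. The piecewise affine interpolant of $\varphi$ has the same values on $\p\omega'$, and its gradient differs from $\nabla\varphi$ by $O(\gamma)$. Tile each simplex and apply Lemma \ref{lem:round} with $h=\gamma$ in every cube. By the uniformity in that lemma, the result is a pattern on $\omega$. Its gradients are within $C\gamma$ of the compact range of $\nabla\psi$.
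\end{proof}

\section{A barrier for laminates and an oscillation which crosses it}\label{sec:barrier}

The following proposition is the core of the construction. The objects in it do not depend on $L$.

\begin{prop}\label{prop:barrier}
There are points $B,W^+,W^-\in\{\mu=0\}$, a nonempty compact set $S\subset\{|\mu|=\frac12\}$ and a continuous function $\Phi:\{\mu<\frac34\}\to\R$ with the following properties.
\begin{itemize}
\item[(a)] $\tau(W^-)<\tau<\tau(W^+)$ on $S\cup\{B\}$, and $q_i(B-W^\pm)>0$ for $i=1,2$.
\item[(b)] $\Phi<0$ on $S\cup\{W^-\}$, $\Phi(W^+)=0$, and $\Phi(z)\ge-C|z-W^+|^2$ near $W^+$.
\item[(c)] For every compact convex $D\subset\{\mu<\frac34\}$ and every $\gamma>0$, the function $\Phi+\gamma|\cdot|^2$ is $\Lambda_L$-convex on $D$ for all large $L$.
\item[(d)] For every $\gamma>0$ and all large $L$ we have $0\to\{G:\dist(B+z(G),S)<\gamma\}$.
\end{itemize}
\end{prop}

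\begin{proof}
\emph{Step 1: A $\Lambda_\infty$-convex function.} For $\mu<\frac34$ define
\begin{align}\label{eq:f}
\begin{split}
f(z)&:=\frac{\sigma^2}{1-\mu}-\mu\tau^2-\tau\zeta+(\zeta-\tau)^2\\
&\phantom{:}=\frac{q_1(z)}{1-\mu}+\Big(\zeta-\tau+\frac{\mu\tau}{2(1-\mu)}\Big)^2+\frac{(3-4\mu)\mu^2\tau^2}{4(1-\mu)^2}.
\end{split}
\end{align}
By the first expression, $f$ is convex on each hyperplane $\{\tau=\mathrm{const}\}$ and nonnegative on $\{\tau=0\}$. For fixed $\mu$ it is a quadratic form in $(\tau,\sigma,\zeta)$, which by the second expression is nonnegative where $q_1\ge0$. Every direction in $\Lambda_\infty$ has $\tau=0$, or has $\mu=0$ and $q_1\geq0$. Hence $f$ is $\Lambda_\infty$-convex.

\emph{Step 2: The resonance.} We claim that there are $T>0$ and $p,Y\in C_c^\infty(-T,T)$ with $|Y'|\le\frac14$ and
\begin{align}\label{eq:neg}
\int_{-T}^T\Big[\frac{(p''-p)^2}{4(1-Y')}-(1+Y')(p')^2\Big]dt<0 .
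\end{align}
For $p=\cos t$ and $Y=-\frac1{10}\sin2t$ the integrand equals
\[
(1+Y')\cos2t+\frac{(Y')^2}{1-Y'}\cos^2t .
\]
The first term has mean $-\frac1{10}$, and the second is at most $\frac1{20}$. Multiply $p$ and $Y$ by a cut-off with values in $[0,1]$, slope at most $\frac12$ and transition layers of fixed shape. Then $|Y'|\le\frac15+\frac1{20}$, and \eqref{eq:neg} holds once the cut-off equals one on sufficiently many periods.

From now on $p$ and $Y$ are evaluated at $x_2$. Set
\[
\tau_*:=-p'\sin x_1,\qquad\sigma_*:=\tfrac12(p''-p)\cos x_1,\qquad k:=\frac{\sigma_*^2}{1-Y'}-(1+Y')\tau_*^2 .
\]
Let $\bar k(x_2)$ be the mean of $k$ in $x_1$. By \eqref{eq:neg}, the mean of $\bar k$ over $(-T,T)$ is a negative number $-c_0$. Put $g:=-c_0-\bar k$ and $\Gamma(x_2):=\int_{-T}^{x_2}g$, so that $\Gamma(\pm T)=0$.

\emph{Step 3: From an integral to a pointwise inequality.} For large $b>0$ let
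\[
B_0:=(-b,-b,-b,0,0,0),\qquad H(z):=\rho+2b^2\mu+f(z).
\]
With a function $\Theta(x_1,x_2)$ to be chosen, consider on $\R\times[-T,T]$ the maps
\begin{align*}
\psi&:=\big(p'\cos x_1+2bY,\ -p\sin x_1+\Gamma/b,\ 2\Theta+2LY\big),\\
z_*&:=B_0+\big(\tau_*,\ \sigma_*+bY',\ \tau_*+g/b,\ \p_1\Theta,\ 0,\ Y'\big).
\end{align*}
Differentiating gives
\begin{align}\label{eq:psi}
B_0+z(\nabla\psi)=z_*+(0,0,0,0,0,\p_2\Theta/L),
\end{align}
and inserting $z_*$ into the first line of \eqref{eq:f} gives
\[
H(z_*)=-c_0+\frac{g^2}{b^2}+\p_1\Theta+\Big[k-\bar k+2b(1+Y')\tau_*-2b\sigma_*-\frac{g\tau_*}{b}\Big].
\]
The bracket is periodic in $x_1$ with mean zero, and it vanishes near $x_2=\pm T$. Let $-\Theta$ be its integral from $0$ to $x_1$. Then $\Theta$ does not depend on $L$, the map $\psi$ satisfies the assumptions of Lemma \ref{lem:taper}, and $H(z_*)=-c_0+g^2/b^2$. We fix $b$ so large that the range $S_0$ of $z_*$, which is compact, satisfies
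\[
S_0\subset\{H<0,\ \tau<0,\ \eta=0,\ |\mu|\le\tfrac14\}.
\]

\emph{Step 4: Moving to the hyperplanes $\mu=\pm\frac12$.} For $z\in S_0$ let
\[
\alpha_1:=-\frac{\sigma}{1-\mu},\qquad\alpha_2:=\alpha_1^2+\tau^2-2b^2,\qquad X(z):=(0,\alpha_1,0,\alpha_2,0,1).
\]
On the line $z+tX(z)$ the term $\sigma^2/(1-\mu)$ takes the values $\alpha_1^2(1-\mu(z)-t)$. So $H$ is constant on this line, and the compact set
\[
S_1:=\{z+(\pm\tfrac12-\mu(z))X(z):\ z\in S_0\}
\]
lies in $\{H<0,\ \tau<0,\ \eta=0,\ |\mu|=\frac12\}$. For $a=(2\alpha_1,0,2L)$ and $n=(\alpha_2/L,1,0)$ we have $z(a\otimes n)=X(z)+O(1/L)$, uniformly on $S_0$.

By Lemma \ref{lem:taper} and \eqref{eq:psi}, there is a pattern such that, for each of its gradients $G$, the point $B_0+z(G)$ is within $O(1/L)$ of some $z\in S_0$. Split $G$ along the corresponding $a\otimes n$, with $t_0=\frac12-\mu(z)$ and $t_i=-\frac12-\mu(z)$. This proves (d) with $(B_0,S_1)$ in place of $(B,S)$.

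\emph{Step 5: The barrier.} Let $W^-:=B_0+(-t,1,0,-t',0,0)$. Choose $t>0$ so large that $\tau(W^-)<\min_{S_1}\tau$, and then $t'>0$ so large that $H(W^-)<0$. Note that $q_i(B_0-W^-)>0$ for $i=1,2$. For $N>\sqrt b$ set
\begin{align*}
W^+&:=B_0+(N^2,N^2,N^2,-N,1,0),\\
\Phi_1(z)&:=\frac1{2N}\,q_2(z-W^+)-\frac{2b^2}{N^2}\,\mu\,\big(\tau-\tau(W^+)\big),\\
\Phi&:=\begin{cases}\Phi_1+f&\text{if }\tau\le0,\\ \Phi_1+\max\{f,0\}&\text{if }\tau\ge0.\end{cases}
\end{align*}
The two cases agree on $\{\tau=0\}$ by Step 1. On $\{\eta=0\}$ we compute
\[
\Phi_1=\rho+2b^2\mu+\frac{\rho^2+\tau+b}{2N}-\frac{2b^2\mu(\tau+b)}{N^2}.
\]
Thus $\Phi\to H$ uniformly on $S_1\cup\{W^-\}$ as $N\to\infty$. We fix $N$ such that $\Phi<0$ on this set. Moreover $\tau(W^+)>0$, $f(W^+)=0$, and $\Phi_1$ is a quadratic form in $z-W^+$. This gives the two assertions on $W^+$ in (b).

Both $\Phi_1$ and $\Phi_1+f$ are smooth and $\Lambda_\infty$-convex, so Lemma \ref{lem:limit} applies to them. Hence, for large $L$, the function $\Phi+\gamma|\cdot|^2$ is convex on each $\Lambda_L$-segment in $D$ which lies in $\{\tau\le0\}$ or in $\{\tau\ge0\}$. At a point where a segment crosses $\{\tau=0\}$, it is touched from below by $\Phi_1+f+\gamma|\cdot|^2$, which is smooth. So it has no concave kink there, and (c) follows.

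Finally, let $X_0:=(0,0,1,0,1,0)$, $B:=B_0+\kappa X_0$ and $S:=S_1+\kappa X_0$ with a small $\kappa>0$. This translation does not affect (d) and preserves the strict inequalities obtained so far. It also gives $q_1(B-W^+)=q_2(B-W^+)=\kappa N^2>0$, which completes (a).
\end{proof}

\section{The wells}\label{sec:wells}

We now choose parameters $r$, $\beta$ and $L$, in this order.

For $t\in[\tau(W^-),\tau(W^+)]$ let $P(t)$ be the point of the polygonal line $[W^-,B]\cup[B,W^+]$ at which $\tau=t$. Define
\[
Z:=\{z:\dist(z,S)\le2r\},\qquad w(z):=P(\tau(z))+\frac{\frac12+3r}{|\mu(z)|}\big(z-P(\tau(z))\big)\quad(z\in Z).
\]
Then $z$ lies strictly between $w(z)$ and $P(\tau(z))$, the three points have the same $\tau$-coordinate, and $|\mu|=\frac12+3r$ on $w(Z)$. As $r\to0$, the sets $Z$ and $w(Z)$ converge to $S$. We fix $r<\min\{\frac1{12},|B-W^\pm|\}$ so small that $\tau(W^-)<\tau<\tau(W^+)$ on $Z$ and $\Phi<0$ on $w(Z)$.

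For small $\beta>0$ take a finite $\beta/8$-dense subset of $w(Z)$, and replace each point by its two translates by $\pm\beta/2$ in the $\tau$-direction. Then move each point by less than $\beta/8$, first to make the $\tau$-coordinates distinct and then to make $|\mu|$ strictly increasing in $\tau$. The latter is possible because $|\mu|$ is constant on $w(Z)$. Add $W^\pm$, and list the resulting points as $W_1,\dots,W_m$ by increasing $\tau$. For small $\beta$ they satisfy:
\begin{itemize}
\item[(W1)] $W_1=W^-$, $W_m=W^+$, $\tau(W_1)<\dots<\tau(W_m)$, and $\Phi(W_j)<0$ for $j<m$.
\item[(W2)] $0=|\mu(W_1)|<|\mu(W_2)|<\dots<|\mu(W_{m-1})|<\frac34$.
\item[(W3)] For each $z\in Z$ there are points $V_\pm\in\{W_2,\dots,W_{m-1}\}$ with $|V_\pm-w(z)|\le\beta$ and $\pm(\tau(V_\pm)-\tau(z))\ge\beta/4$.
\end{itemize}
The \emph{wells} are the strains $M_L(W_j)$. We use two kinds of splittings \eqref{eq:split} adapted to them.

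\emph{Type A.} Suppose that $t_-<0<t_+$, that $A_\pm$ are wells, and that $t\mapsto\det(\sym(G+t\,a\otimes n)-A_\pm)$ has a simple zero at $t_\pm$. Take $t_0=t_+$. For $n_i$ close to $n$, let $t_i$ be the simple zero of $t\mapsto\det(\sym(G+t\,a\otimes n_i)-A_-)$ near $t_-$. Each child $G'$ is then arbitrarily close to one of the matrices $G+t_\pm a\otimes n$, and $\sym G'-A_\pm$ is singular for the corresponding sign.

\emph{Type B.} Suppose that $A$ is a well and that $A-\sym G=a\odot n$ is a twin, factored as in \eqref{eq:twin}. Take $t_0=1$ and $t_1=t_2=t_3<0$. One child has symmetric part exactly $A$. The symmetric parts of the other three can be placed arbitrarily close to any prescribed point beyond $\sym G$ on the ray from $A$ through $\sym G$.

\begin{lem}[Return to $B$]\label{lem:return}
If $\beta$ is sufficiently small, then the following holds for all large $L$. Every $G$ with $z(G)\in Z$ is the root of a finite tree of splittings of types A and B such that each leaf $G'$ either is the first child of a splitting of type B, so that $\sym G'$ is a well, or satisfies $|z(G')-B|<r/2$. Leaves of the first kind occur.
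\end{lem}

\begin{proof}
Write $z=z(G)$ and $P=P(\tau(z))$. The constants below do not depend on $G$, $\beta$ or $L$. We assume $\beta\le r/6$.

\emph{Step 1: Reaching a twin.} Take $V_\pm$ from (W3). Along $e_1\otimes e_1$ only $\tau$ varies, and $|\mu(z-V_\pm)|\ge r-\beta$. By \eqref{eq:det1}, the function $t\mapsto\det(\sym(G+t\,e_1\otimes e_1)-M_L(V_\pm))$ is affine, and for large $L$ it has a simple zero at
\[
t_\pm=\tau(V_\pm)-\tau(z)+O(1/L).
\]
Thus $t_-<0<t_+$ for large $L$. A splitting of type A gives children with coordinates $z'$ such that $|z'-z|\le2\beta$ and $M_L(z'-V)$ is singular, where $V$ is $V_+$ or $V_-$. As $|\mu(z'-V)|\ge r/2$, the lower right $2\times2$ minor of this matrix is negative for large $L$. So it is a twin.

\emph{Step 2: Splitting off the well $M_L(V)$.} The ray from $w(z)$ through $z$ crosses $\{\mu=0\}$ at $P$, and does so transversally, uniformly in $z\in Z$. Hence, on the ray from $V$ through $z'$, the segment $J$ on which $|\mu|\le\beta$ lies beyond $z'$ and within $C\beta$ of $P$.

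Let $W:=W^+$ if $\tau(P)\ge\tau(B)$, and $W:=W^-$ otherwise. Then $P-W=\lambda(B-W)$ with $c\le\lambda\le1$. By Proposition \ref{prop:barrier}(a), for small $\beta$ and all $z''$ within $C\beta$ of $P$,
\begin{align}\label{eq:nondeg}
q_1\ge c,\quad q_2\ge c,\quad|\tau|\ge c\qquad\text{at }z''-W .
\end{align}
Recall that $\mu(W)=0$. For large $L$ the quantity $L\tau\mu-\sigma\rho$, evaluated at $z''-W$, therefore changes sign as $z''$ runs through $J$. Apply a splitting of type B aimed at one of its zeros. The first child is a leaf. The other three can be chosen with coordinates $z''$ such that $|z''-P|\le C\beta$ and
\begin{align}\label{eq:between}
(L\tau\mu-\sigma\rho)^2<q_1q_2\qquad\text{at }z''-W .
\end{align}

\emph{Step 3: Reaching a second twin.} Along $e_2\otimes e_3$ only $\mu$ varies. By \eqref{eq:det2}, \eqref{eq:nondeg} and \eqref{eq:between}, the function $\det M_L(\cdot-W)$ has two simple zeros on this line. They lie on opposite sides of $z''$, at distance $O(1/L)$. For large $L$, a splitting of type A gives children with coordinates $z'''$ such that $|z'''-P|\le C\beta$ and $M_L(z'''-W)$ is singular. This matrix is a twin because $q_1>0$.

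\emph{Step 4: Splitting off the well $M_L(W)$.} The point $W+\frac{1+\beta}{\lambda}(z'''-W)$ lies beyond $z'''$ and within $C\beta$ of $B$. Aim a splitting of type B at it. If $C\beta<r/2$, all four children are admissible leaves.
\end{proof}

We fix such a $\beta$. This determines $m$ and $W_1,\dots,W_m$.

\section{Absence of laminates}\label{sec:nolam}

We separate each well from those preceding it.

\begin{lem}[Separation]\label{lem:sep}
For all large $L$ and each $j\in\{2,\dots,m\}$ there are a bounded open set $D_j\subset\Sy$ and a function $g_j\in C^\infty(\Sy)$ such that
\begin{itemize}
\item[(i)] $M_L(W_j)\in D_j$, and $M_L(W_i)\notin\overline{D_j}$ for $i<j$;
\item[(ii)] $g_j>0$ on $\p D_j$, and $g_j(M_L(W_i))<0$ for $i\le j$;
\item[(iii)] $D^2g_j(A)[X,X]\ge c|X|^2$ for all $A\in\Sy$ and $X\in\Lambda$, with some $c=c(L)>0$.
\end{itemize}
\end{lem}

\begin{proof}
We work in the coordinates $z$. Let $\Psi_m:=\Phi$, and for $2\le j<m$ let
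\[
\Psi_j(z):=-\sgn(\mu(W_j))\,\big(\tau-\tau(W_j)\big)\big(\mu-\mu(W_j)\big).
\]
By (W1), (W2) and Proposition \ref{prop:barrier}(b), in all cases
\[
\Psi_j(W_i)<0\ \text{ for }i<j,\qquad\Psi_j(W_j)=0,\qquad\Psi_j(z)\ge-C|z-W_j|^2\ \text{ near }W_j .
\]
Choose $\gamma>0$ so small that
\[
\Psi:=\Psi_j+\gamma|z-W_j|^2+\gamma\,(\tau(W_j)-\tau)
\]
is still negative at $W_1,\dots,W_{j-1}$. On $\mathcal C:=\conv\{W_1,\dots,W_j\}$ we have $\tau(W_j)-\tau\ge c|z-W_j|$ by (W1). So there is a small open ball $D$ centred at $W_j$, whose closure contains no other $W_i$, such that $\Psi>0$ on $\p D\cap\mathcal C$.

Subtract a small positive constant from $\Psi$. Then $\Psi<0$ at $W_1,\dots,W_j$, and $\Psi>0$ on $\p D\cap\mathcal C'$, where $\mathcal C':=\{\dist(\cdot,\mathcal C)\le2\kappa\}\subset\{\mu<\frac34\}$ and $\kappa>0$ is small. None of these choices depends on $L$. For large $L$, the function $\Psi$ is $\Lambda_L$-convex on $\mathcal C'$. This follows from Proposition \ref{prop:barrier}(c) if $j=m$, and from Lemma \ref{lem:limit} otherwise.

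Pick $C_0>0$ with $C_0\kappa>\max_{\mathcal C'}\Psi$, and let $\Xi:=C_0(\dist(\cdot,\mathcal C)-\kappa)$. Define $g:=\max\{\Psi,\Xi\}$ on $\mathcal C'$ and $g:=\Xi$ elsewhere. The function $\Xi$ is convex and $g=\Xi$ near $\p\mathcal C'$. Since convexity on lines is a local property, $g$ is $\Lambda_L$-convex on $\R^6$. It is negative at $W_1,\dots,W_j$ and positive on $\p D$. These signs survive if we mollify $g$ slightly and add a small multiple of $|z|^2$. Transporting $g$ and $D$ by $M_L$ gives $g_j$ and $D_j$.
\end{proof}

We now fix $L$ so large that Lemmas \ref{lem:return} and \ref{lem:sep} hold, and that Proposition \ref{prop:barrier}(d) holds with $\gamma=r$. Let $\mathcal O$ be an open neighbourhood of $(M_L(W_1),\dots,M_L(W_m))$ so small that Lemma \ref{lem:sep}(i) and (ii) hold with $e^{(i)}$ in place of $M_L(W_i)$ for all tuples in $\mathcal O$. We will shrink $\mathcal O$ once more in Section \ref{sec:exact}.

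\begin{proof}[Proof of Theorem \ref{thm:lin}(i)]
Let $\nu=\sum_i\nu_i\delta_{e^{(i)}}$ be a laminate, and let $j$ be the largest index with $\nu_j>0$. We may assume $j\ge2$. Define
\[
g^{in}:=\begin{cases}g_j&\text{in }D_j,\\ \max\{g_j,0\}&\text{elsewhere},\end{cases}\qquad
g^{out}:=\begin{cases}\max\{g_j,0\}&\text{in }D_j,\\ g_j&\text{elsewhere}.\end{cases}
\]
Both functions are $\Lambda$-convex, because $g_j>0$ near $\p D_j$. First, $g^{in}(\bar\nu)\le\nu_jg_j(e^{(j)})<0$, so $\bar\nu\in D_j$. Therefore
\[
0\le g^{out}(\bar\nu)\le\sum_{i<j}\nu_i\,g_j(e^{(i)}),
\]
and $\nu_i=0$ for all $i<j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlin}(i)]
Let $\mathcal A(F):=(F^tF-I)/(2\delta)$. On the $i$-th well, $\mathcal A=e^{(i)}+\frac\delta2(e^{(i)})^2$, and for small $\delta$ these strains form a tuple in $\mathcal O$. With $\|\cdot\|$ the operator norm, consider the rank-one convex function
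\[
\Xi(F):=\delta^{-1}\max\{\|F\|-1,\ 1-\det F\}-C_1,
\]
where $C_1$ is chosen so that $\Xi<0$ on $K_\delta$ for all small $\delta$. On $\{\Xi\le1\}$ all singular values of $F$ are within $C\delta$ of one. In particular $|\mathcal A|\le C$ there, uniformly in $\delta$. We have
\begin{align}\label{eq:green}
\mathcal A(F+t\delta\,a\otimes n)=\mathcal A(F)+t\,(F^ta)\odot n+\tfrac\delta2t^2|a|^2\,n\otimes n .
\end{align}
By Lemma \ref{lem:sep}(iii), at points of $\{\Xi\le1\}$ the second derivative of $g_j\circ\mathcal A$ along this line is at least $(c-C\delta)|a|^2|n|^2$. This is nonnegative for small $\delta$.

Take $C_2>0$ larger than the supremum of $g_j\circ\mathcal A$ on $\{\Xi\le1\}$. Define $\hat g_j:=\max\{g_j\circ\mathcal A,C_2\Xi\}$ on $\{\Xi\le1\}$ and $\hat g_j:=C_2\Xi$ elsewhere. This function is rank-one convex, negative on the first $j$ wells, and positive on the boundary of $\mathcal A^{-1}(D_j)$. The previous proof, with $\hat g_j$ and $\mathcal A^{-1}(D_j)$ in place of $g_j$ and $D_j$, shows that any laminate $\nu$ on $K_\delta$ is supported in a single well $SO(3)U$.

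Since $\pm\det$ are rank-one convex, $R:=\bar\nu U^{-1}$ has determinant one. Also $\|R\|\le1$, so $R\in SO(3)$. Hence $\int|FU^{-1}-R|^2d\nu(F)=3-|R|^2=0$, and $\nu$ is a Dirac mass.
\end{proof}

\section{Existence of exactly stress-free solutions}\label{sec:exact}

Define the bounded open sets
\[
\mathcal U:=\{G\in\R^{3\times3}:\ |z(G)-B|<r/2,\ |G-G^t|<1\},\qquad\mathcal B:=\mathcal U\cap\Sy .
\]
By the choice of $r$, no well $M_L(W_j)$ lies in $\overline{\mathcal B}$. So $K\cap\mathcal B=\emptyset$ if $\mathcal O$ is small. To treat the linear and the nonlinear problem together, we set
\[
\mathcal E_\delta(G):=\sym G+\tfrac\delta2G^tG\qquad(\delta\ge0).
\]
For $\delta>0$ this equals $\mathcal A(I+\delta G)$.

\begin{prop}[The loop]\label{prop:loop}
After shrinking $\mathcal O$, there is $\delta_0>0$ such that for all $(A_1,\dots,A_m)\in\mathcal O$ and $\delta\in[0,\delta_0]$ there are finite sets $\mathcal W,\mathcal L\subset\R^{3\times3}$ with the following properties.
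\begin{itemize}
\item[(i)] Each $G\in\mathcal W$ satisfies $\mathcal E_\delta(G)\in\{A_1,\dots,A_m\}$ and $\det(I+\delta G)>0$.
\item[(ii)] Each $G\in\mathcal L$ satisfies $\sym G\in\mathcal B$ and $I+\delta G\in SO(3)(I+\delta\mathcal B)$.
\item[(iii)] Each $G\in\mathcal U$ satisfies $G\to\mathcal W\cup\mathcal L$, with values in $\mathcal W$ on a set of positive measure.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: The unperturbed problem.} Let $\delta=0$ and $A_j=M_L(W_j)$. By Lemma \ref{lem:round} with $h=r/10$, there is a single finite set $\mathcal G_0\subset\{G:|z(G)-B|<r\}$ such that $G\to\mathcal G_0$ for all $G\in\mathcal U$. Adding the pattern from Proposition \ref{prop:barrier}(d) gives a single finite set $\mathcal G\subset\{G:z(G)\in Z\}$ such that $G\to\mathcal G$ for all $G\in\mathcal U$. To each element of $\mathcal G$ attach the tree from Lemma \ref{lem:return}. Let $\mathcal W$ and $\mathcal L$ be the sets of leaves of the first and of the second kind. They satisfy (i)--(iii).

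\emph{Step 2: Perturbation.} We keep $\mathcal G$ and deform the finitely many trees continuously in $(\delta,A_1,\dots,A_m)$, proceeding from the roots to the leaves. At a node $G$ of type A we keep $a$, $n$ and the $n_i$. We adjust $t_0,\dots,t_3$ so that $\mathcal E_\delta(G')-A_j$ is singular for each child $G'$ and its associated well $A_j$. The implicit function theorem permits this, because the zeros were simple.

Each node $G$ of type B is such a child. So $A_j-\mathcal E_\delta(G)$ is singular and close to a twin. It is therefore a twin $\tilde a\odot n$, with factors depending continuously on the parameters by \eqref{eq:twin}. For small $\delta$ the equation
\[
(I+\delta G)^ta+\tfrac\delta2|a|^2n=\tilde a
\]
has a solution $a$ near $\tilde a$, again by the implicit function theorem. By \eqref{eq:green}, or directly if $\delta=0$, it satisfies $\mathcal E_\delta(G+a\otimes n)=A_j$. We split along $a\otimes n$, keeping the numbers $t_i$ and the differences $n_i-n$.

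This gives (i) and (iii) for small perturbations. As $\mathcal B$ is open, the remaining leaves $G$ still have symmetric part in $\mathcal B$. The polar decomposition of $I+\delta G$ reads $R(I+\delta G')$ with $G'=\sym G+O(\delta)$, and $G'\in\mathcal B$ for small perturbations. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}(ii)]
Apply Proposition \ref{prop:loop} with $\delta=0$ and $A_j=e^{(j)}$. For each of the finitely many strains $A\in\{\bar e\}\cup\sym\mathcal L$, fix a pattern $\varphi_A$ as in (iii). Mark those of its cubes on which $A+\nabla\varphi_A\notin\mathcal W$. Their total volume is less than one.

Start with $u_0=\bar ex$ and a tiling of $\Omega$ by marked cubes. On each marked cube $e(u_k)$ equals one of the strains $A$. We obtain $u_{k+1}$ by adding the rescaled pattern $\varphi_A$ there. Then $u_{k+1}-u_k$ vanishes on $\p\Omega$, and its gradient is bounded uniformly in $k$. By Lemma \ref{lem:exh}, this gradient vanishes outside a set whose measure decays geometrically. Hence $u_k-\bar ex$ converges in $W^{1,p}_0$ for all $p<\infty$.

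Unmarked cubes are never modified again, and they form a tiling $(Q_i)$ of $\Omega$. For the limit $u$ and some $s\in(0,1)$ we thus have
\begin{align}\label{eq:final}
e(u)=\sum_ie^{(j_i)}1_{Q_i}\quad\text{a.e.},\qquad\sum_i\ell_i^{3-s}<\infty .
\end{align}
So $u$ solves \eqref{eq:incl}. The $W^{s,1}$ seminorm of $1_{Q_i}$ is at most $C\ell_i^{3-s}$, so $e(u)\in W^{s,1}(\Omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlin}(ii)]
Apply Proposition \ref{prop:loop} with $A_j=e^{(j)}+\frac\delta2(e^{(j)})^2$. By (i), $I+\delta\mathcal W\subset K_\delta$. By (ii), the compact set $SO(3)(I+\delta\mathcal L)$ is covered by the open sets $R(I+\delta\mathcal U)$, $R\in SO(3)$. Choose a finite set $\mathcal R\ni I$ of rotations which suffices for this covering, and put
\[
K'_\delta:=\mathcal R(I+\delta\mathcal W),\qquad\mathcal L':=\mathcal R(I+\delta\mathcal L)\cup\{I+\delta\bar e\}.
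\]
Every $F$ in the finite set $\mathcal L'$ has the form $R(I+\delta G)$ with $R\in\mathcal R$ and $G\in\mathcal U$. If $\varphi$ is the pattern for $G$ from (iii), then the pattern $\delta R\varphi$ shows that $F\to K'_\delta\cup\mathcal L'$, with values in $K'_\delta$ on a set of positive measure. Iterate as in the previous proof, starting from $(I+\delta\bar e)x$. All gradients stay in the finite set $K'_\delta\cup\mathcal L'$. The limit $y$ is therefore Lipschitz, has the required boundary values, and satisfies $\nabla y\in K'_\delta$ a.e.
\end{proof}

\part{Quantitative Results}\label{part:2}

\section{Proof of Theorem \ref{thm:scaling}}

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
\emph{Step 1: The upper bound.} Let $u$ be the solution in \eqref{eq:final}. Put $\chi:=e(u)$ on the cubes with $\ell_i\ge\epsilon$, and $\chi:=e^{(1)}$ elsewhere. Then
\[
\int_\Omega|e(u)-\chi|^2dx+\epsilon|D\chi|(\Omega)\le C\sum_{\ell_i<\epsilon}\ell_i^3+C\epsilon\sum_{\ell_i\ge\epsilon}\ell_i^2\le C\epsilon^s\sum_i\ell_i^{3-s}.
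\]

\emph{Step 2: The lower bound.} Suppose that it fails. Then there are admissible pairs $(u_k,\chi_k)$ with $\|e(u_k)-\chi_k\|_{L^2}\to0$ and $|D\chi_k|(\Omega)\to0$. By compactness in $BV$, a subsequence of $(\chi_k)$ converges in $L^1$ to a constant, which belongs to $K$. The mean of $e(u_k)$ is $\bar e$, so this constant equals $\bar e$. This contradicts $K\cap\mathcal B=\emptyset$.
\end{proof}

\end{document}
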